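\documentclass[reqno]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Positive harmonic functions and Martin boundaries of amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a countable group is amenable if and only if it carries a symmetric irreducible random walk whose positive harmonic functions are all constant. More generally, such functions can be forced to be invariant under any given amenable normal subgroup. For the full Martin boundary the dividing line is different: on an infinite finitely generated group it can be made a single point exactly when the growth is subexponential. We also show that the same growth condition characterizes Monod's fixed-point property for cones. The first result extends to locally compact groups and discrete quantum groups.
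\end{abstract}

\section*{Introduction}

Furstenberg~\cite{F} conjectured that a group is amenable if and only if it admits an irreducible random walk without nonconstant bounded harmonic functions. This was proved by Kaimanovich and Vershik~\cite{KV} and by Rosenblatt~\cite{R2}. Positive harmonic functions have been much harder to exclude. They are constant for symmetric walks on nilpotent groups by a theorem of Margulis~\cite{Mar}, and for finitely supported symmetric walks on groups of polynomial growth~\cite{HSC}. In the other direction, following a conjecture of Lyons and Sullivan~\cite{LS} and work of Bougerol and \'Elie~\cite{BE}, Amir and Kozma~\cite{AK} and Polymerakis~\cite{P} showed that on a group of exponential growth every finitely supported irreducible walk has a nonconstant positive harmonic function.

In this note we settle Furstenberg's problem for positive harmonic functions, and also for the Martin boundary. The two answers are different. Every countable amenable group has a symmetric irreducible walk with only constant positive harmonic functions. A walk whose Martin boundary is a single point exists on an infinite finitely generated group if and only if the growth is subexponential. As far as we know, no group of exponential growth was previously known to carry a walk of the first kind. Our measures have infinite support, which is unavoidable for exponential growth. In particular, we do not answer the question of Amir and Kozma about finitely supported walks on the Grigorchuk group.

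The starting point is an argument of Malacarne and Neshveyev~\cite{MN}, who proved that positive harmonic functions on a discrete quantum group are invariant under finite normal quantum subgroups. They split off from the Markov operator a part which averages over the subgroup, obtain a strict contraction, and control unbounded functions by a domination inequality and a Doob transform. We run this scheme at infinitely many scales, with the Haar measure replaced by F\o lner measures as in~\cite{KV,R2}. The averaging now leaves errors. They are small in total variation, but this says nothing about their pairing with an unbounded function. The new ingredient is to build the later steps of the walk so that they dominate the errors made by the earlier ones.

Our walks turn stationary elements of cones into invariant ones, which leads to the question when invariant elements exist. Monod~\cite{Mo} proved that his fixed-point property for cones holds for groups of subexponential growth, and left open whether it can hold for a group of exponential growth, see also~\cite{Ro}. We show that it cannot. In the last section we return to the setting of~\cite{MN} and extend the result on positive harmonic functions to discrete quantum groups, as well as to locally compact groups.

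\bigskip

\section{Invariance of harmonic functions under amenable normal subgroups}\label{sec:inv}

Let $G$ be a countable group. Measures on $G$ are finite and positive unless stated otherwise. We write convolution as juxtaposition and denote by $\check\nu$ the image of $\nu$ under inversion. For a signed measure $\nu$ we denote by $|\nu|$ its variation and by $\|\nu\|$ the total mass of $|\nu|$. A probability measure $\mu$ is \emph{symmetric} if $\check\mu=\mu$, and \emph{generating} if its support generates $G$ as a semigroup.

For a measure $\nu$ and a function $h\ge0$ put
$$
\nu(h)=\sum_y\nu(y)h(y)\in[0,\infty],\qquad (P_\nu h)(x)=\sum_y\nu(y)h(xy).
$$
Then $P_\omega P_\nu=P_{\omega\nu}$ and $(\omega\nu)(h)=\omega(P_\nu h)$. By a \emph{positive $\mu$-harmonic function} we mean a function $h\colon G\to[0,\infty)$ such that $P_\mu h=h$. No growth condition is imposed on $h$.

\begin{theorem}\label{thm:inv}
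Let $N$ be an amenable normal subgroup of a countable group $G$, and let $\alpha$ be a symmetric probability measure on $G$. Then there is a symmetric probability measure $\mu\ge\alpha/2$ on $G$ such that every positive $\mu$-harmonic function is constant on the cosets of $N$.
\end{theorem}

For finite $N$ every generating measure has this property by~\cite{MN}. For amenable $N$ and bounded harmonic functions, measures with this property were constructed by Kaimanovich~\cite{K}.

\begin{corollary}\label{cor:amen}
A countable group is amenable if and only if it admits a symmetric generating probability measure for which all positive harmonic functions are constant.
\end{corollary}

\begin{proof}
For an amenable group apply Theorem~\ref{thm:inv} with $N=G$ and $\alpha$ of full support. The converse is classical. For $f\in\ell^\infty(G)$, the pointwise Banach limit of $(P_\mu^nf)_n$ is a bounded harmonic function, hence a constant, and this constant defines a left invariant mean.
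\end{proof}

We will deduce Theorem~\ref{thm:inv} from the following statement, which is formulated so that it can be used again in Section~\ref{sec:quantum}.

\begin{proposition}\label{prop:main}
Let $(\omega_i)_{i\ge1}$ be probability measures on $G$. Assume that there is a net of probability measures $u_m$ such that
\begin{equation}\label{eq:reiter}
\lim_m\|(\omega_i-\delta_e)\theta u_m\|=0\quad\text{for all } i \text{ and all measures }\theta.
\end{equation}
Then for every symmetric probability measure $\alpha$ there is a symmetric probability measure $\mu\ge\alpha/2$ such that $\omega_i(h)=h(e)$ for all $i$ and all positive $\mu$-harmonic functions $h$.
\end{proposition}

The next lemma is the form in which we use the splitting argument of~\cite{MN}.

\begin{lemma}\label{lem:split}
Assume a probability measure $\mu$ is a sum $L+U$ of two measures such that $U\ge cL$ for some $c>0$. Put $R=\sum_{n\ge0}L^n$, where $L^0=\delta_e$. Then for every positive $\mu$-harmonic function $h$ and every measure $\omega$ we have
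$$
\omega(h)=(\omega RU)(h).
$$
\end{lemma}

\begin{proof}
Since $L\le(1+c)^{-1}\mu$, we have $P_Lh\le(1+c)^{-1}h$. In other words, the Doob transform of $P_L$ by $h$ is a strict contraction. Hence $P_L^nh\to0$ pointwise. Iterating the identity $h=P_Uh+P_Lh$ we get
$$
h=\sum_{j<n}P_L^jP_Uh+P_L^nh.
$$
It follows that $h=P_{RU}h$, and it remains to integrate with respect to $\omega$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
The measure will have the form
\begin{equation}\label{eq:mu}
\mu=\sum_{k\ge1}2^{-k}\alpha_k,
\end{equation}
where the $\alpha_k$ are symmetric probability measures. For $k\ge2$ we write
\begin{equation}\label{eq:LUR}
L_k=\sum_{j<k}2^{-j}\alpha_j,\qquad U_k=\sum_{j\ge k}2^{-j}\alpha_j,\qquad R_k=\sum_{n\ge0}L_k^n.
\end{equation}
Note that $\|U_k\|=2^{1-k}$ and $\|R_k\|=2^{k-1}$, and that $L_k$ and $R_k$ depend only on $\alpha_1,\dots,\alpha_{k-1}$. For $k\ge2$, define the error made by $\alpha_k$ as the measure
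\begin{equation}\label{eq:beta}
\beta_k=\sum_{i=1}^k\sum_{n=2}^k\big|(\omega_i-\delta_e)R_n\alpha_k\big|.
\end{equation}
We put $\alpha_1=\alpha$ and choose $\alpha_k$ for $k\ge2$ inductively so that
\begin{enumerate}
\item[(a)] $\|\beta_k\|\le4^{-k}$;
\item[(b)] $\beta_jR_{j+1}\alpha_k\le\alpha_k$ for $2\le j<k$;
\item[(c)] $\alpha_k\ge c_kL_k/4$ for some $c_k>0$.
\end{enumerate}

Assume $\alpha_1,\dots,\alpha_{k-1}$ have been chosen. By (a), the measure
$$
\kappa_k=\sum_{j=2}^{k-1}\beta_jR_{j+1}
$$
has mass at most $\sum_{j\ge2}2^{-j}=1/2$. Therefore
$$
\gamma_k=(1-\|\kappa_k\|)\sum_{n\ge0}\kappa_k^n
$$
is a probability measure such that $\kappa_k\gamma_k\le\gamma_k$ and $\gamma_k\ge\delta_e/2$. For an index $m$ and a number $c_k\in(0,1)$, both to be specified, put
$$
\alpha_k=\gamma_k\Big((1-c_k)\,u_m\,\alpha\,\check u_m+c_k\frac{L_k}{\|L_k\|}\Big)\check\gamma_k.
$$
This is a symmetric probability measure. Property (b) holds because $\beta_jR_{j+1}\le\kappa_k$ and $\kappa_k\gamma_k\le\gamma_k$. Property (c) holds because $\gamma_k\ge\delta_e/2$ and $\check\gamma_k\ge\delta_e/2$. Finally,
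$$
\|(\omega_i-\delta_e)R_n\alpha_k\|\le\|(\omega_i-\delta_e)R_n\gamma_ku_m\|+2^nc_k.
$$
The sum \eqref{eq:beta} is finite, and the measures $R_n\gamma_k$ with $n\le k$ do not depend on $m$ or $c_k$. So by \eqref{eq:reiter} we can choose $m$ and $c_k$ such that (a) holds. This completes the construction.

\smallskip

Now let $h$ be a positive $\mu$-harmonic function. By (c), Lemma~\ref{lem:split} applies to each of the decompositions $\mu=L_k+U_k$, $k\ge2$. By (b), for every $j\ge2$ we have
$$
\beta_jR_{j+1}U_{j+1}=\sum_{k>j}2^{-k}\beta_jR_{j+1}\alpha_k\le U_{j+1}\le\mu.
$$
Hence
\begin{equation}\label{eq:dom}
\beta_j(h)=(\beta_jR_{j+1}U_{j+1})(h)\le\mu(h)=h(e).
\end{equation}

Fix $i$ and take $n\ge\max\{i,2\}$. By \eqref{eq:beta}, for every $k\ge n$ we have
$$
\omega_iR_n\alpha_k\le R_n\alpha_k+\beta_k\qquad\text{and}\qquad R_n\alpha_k\le\omega_iR_n\alpha_k+\beta_k.
$$
Multiply these inequalities by $2^{-k}$, sum over $k\ge n$ and evaluate at $h$. By Lemma~\ref{lem:split} we have $(\omega_iR_nU_n)(h)=\omega_i(h)$ and $(R_nU_n)(h)=h(e)$. Together with \eqref{eq:dom} this gives
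$$
\omega_i(h)\le h(e)+2^{1-n}h(e)\qquad\text{and}\qquad h(e)\le\omega_i(h)+2^{1-n}h(e).
$$
Letting $n\to\infty$ we conclude that $\omega_i(h)=h(e)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inv}]
Let $(s_i)_{i\ge1}$ be a sequence running through $N$, and put $\omega_i=\delta_{s_i}$. Let $u_m$ be the uniform measures on a left F\o lner sequence of $N$. Since $N$ is normal, dominated convergence gives
$$
\|(\delta_s-\delta_e)\theta u_m\|\le\sum_{x\in G}\theta(x)\,\|\delta_{x^{-1}sx}u_m-u_m\|\to0
$$
for every $s\in N$ and every measure $\theta$ on $G$. Let $\mu$ be the measure given by Proposition~\ref{prop:main}. If $h$ is a positive $\mu$-harmonic function, then so is $y\mapsto h(xy)$ for every $x\in G$. Therefore $h(xs)=h(x)$ for all $x\in G$ and $s\in N$.
\end{proof}

\begin{remark}
One could try to get \eqref{eq:dom} more directly, by adding a multiple of $\beta_j$ to $\mu$. But this creates a step which averages over nothing, and hence a new error. The factor $\gamma_k$ lets $\beta_j$ enter the walk only in front of a F\o lner measure which is chosen afterwards.
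\end{remark}

\bigskip

\section{Martin boundaries}\label{sec:martin}

Let $G$ be an infinite finitely generated group, with the word length $|\cdot|$ defined by a finite symmetric generating set $S$. Recall that a generating probability measure $\mu$ is \emph{transient} if its Green function $g=\sum_{n\ge0}\mu^n$ is finite. In this case $0<g\le g(e)$, and the Martin kernel is defined by
$$
K(x,y)=\frac{g(x^{-1}y)}{g(y)}.
$$
The functions $K(x,\cdot)$ are bounded. The \emph{Martin boundary} is the boundary of the smallest compactification of $G$ to which they all extend continuously, see~\cite{W}. Thus it is a single point if and only if $K(x,y)$ converges as $y\to\infty$ for every $x$.

\begin{theorem}\label{thm:martin}
For an infinite finitely generated group $G$ the following conditions are equivalent:
\begin{enumerate}
\item[(i)] $G$ has subexponential growth;
\item[(ii)] there is a symmetric transient generating probability measure on $G$ whose Martin boundary is a single point;
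\item[(iii)] there is a transient generating probability measure on $G$ whose Martin boundary is a single point.
\end{enumerate}
\end{theorem}

For a finitely supported measure the Martin kernel at every boundary point is harmonic. So the implication (iii)$\Rightarrow$(i) contains the theorem of~\cite{AK,P} for random walks on groups, and it is the form of that theorem which survives without any assumption on the support. The exponential weights used below are familiar from the work of Jenkins~\cite{J} and Monod~\cite{Mo} on fixed points.

For (iii)$\Rightarrow$(i) we need a standard bound on the level sets of the Green function. It follows from the Sobolev inequality of Varopoulos, see~\cite{VSC}: if the balls of radius $r$ in a group have at least $cr^3$ elements for some $c>0$, then for every finite generating set $S_0$ there is $C$ such that
\begin{equation}\label{eq:sob}
\|\phi\|_6^2\le C\sum_{s\in S_0}\|\phi-\delta_s\phi\|_2^2\quad\text{for all }\phi\in\ell^2(G).
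\end{equation}

\begin{lemma}\label{lem:level}
If $G$ has exponential growth and $\mu$ is a transient generating probability measure, then there is $C$ such that $|\{y: g(y)>\tau\}|\le C\tau^{-3}$ for all $\tau>0$.
\end{lemma}

\begin{proof}
For $0<z<1$ put $g_z=\sum_{n\ge0}z^n\mu^n$ and $\phi=\min\{g_z,\tau\}\in\ell^1(G)$. The convolution $z\mu\phi$ is bounded by both $g_z$ and $\tau$, so $\phi-z\mu\phi\ge0$. The sum of the values of $\phi-z\mu\phi$ equals $(1-z)\|\phi\|_1\le(1-z)\|g_z\|_1=1$. Hence
$$
\frac12\sum_x\mu(x)\|\phi-\delta_x\phi\|_2^2=(\phi,\phi-\mu\phi)\le(\phi,\phi-z\mu\phi)\le\tau.
$$
The support of $\mu$ contains a finite set $S_0$ generating $G$ as a group. By \eqref{eq:sob} we get
$$
\tau^2\,|\{y: g_z(y)>\tau\}|^{1/3}\le\|\phi\|_6^2\le C'\tau,
$$
with $C'$ independent of $z$ and $\tau$. It remains to let $z\to1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:martin}]
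(i)$\Rightarrow$(ii). We again define $\mu$ by \eqref{eq:mu} and use the notation \eqref{eq:LUR}, now with
$$
\alpha_k(x)=Z_k^{-1}e^{-\eps_k|x|},\qquad Z_k=\sum_xe^{-\eps_k|x|}.
$$
By (i), $Z_k$ is finite for every $\eps_k>0$. We choose a sequence $\eps_k$ decreasing to $0$ such that $Z_k\ge16^k$ for all $k$, and
\begin{equation}\label{eq:Mk}
M_k:=2^{1-k}\sum_xR_k(x)e^{2\eps_k|x|}\le1+\frac1k\quad\text{for }k\ge2.
\end{equation}
Both conditions hold once $\eps_k$ is sufficiently small. For the first this is because $G$ is infinite. For the second, note that $\ell(\eps)=\sum_xL_k(x)e^{2\eps|x|}$ is finite for $2\eps<\eps_{k-1}$ and tends to $1-2^{1-k}$ as $\eps\to0$. By the triangle inequality for $|\cdot|$ we have $M_k\le2^{1-k}(1-\ell(\eps_k))^{-1}$ as soon as $\ell(\eps_k)<1$.

Decomposing according to the first occurrence of $U_k$, we get
\begin{equation}\label{eq:first}
\mu^n=L_k^n+\sum_{j<n}L_k^jU_k\mu^{n-1-j}.
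\end{equation}
Since $\sup U_k\le2^{1-k}16^{-k}$, it follows that $\mu^n(e)\le(1-2^{1-k})^n+16^{-k}$. Using this for $4^{k-1}\le n<4^k$ we obtain
$$
\sum_{n\ge4}\mu^n(e)\le\sum_{k\ge2}4^k\big(e^{-2^{k-1}}+16^{-k}\big)<\infty,
$$
so $\mu$ is transient.

Fix $k\ge2$ and put $w=U_kg$. Summing \eqref{eq:first} over $n$ we get $g=R_k+R_kw$. Since $\eps_j\le\eps_k$ for $j\ge k$, the function $U_k$, and hence $w$, satisfies
$$
e^{-\eps_k|x|}w(y)\le w(xy)\le e^{\eps_k|x|}w(y)\quad\text{for all }x,y\in G.
$$
We have $(R_kw)(x^{-1}y)=\sum_vR_k(v)w(v^{-1}x^{-1}y)$, and $2^{1-k}R_k$ is a probability measure. Using \eqref{eq:Mk}, and Jensen's inequality for the lower bound, we get
$$
M_k^{-1}e^{-\eps_k|x|}\le2^{1-k}\,\frac{(R_kw)(x^{-1}y)}{w(y)}\le M_ke^{\eps_k|x|}.
$$
The term $R_k$ in $g=R_k+R_kw$ is negligible at infinity. Indeed, $R_k(y)\le2^{k-1}M_ke^{-2\eps_k|y|}$ by \eqref{eq:Mk}, while $w(y)\ge U_k(y)\ge2^{-k}Z_k^{-1}e^{-\eps_k|y|}$. So $R_k(x^{-1}y)/w(y)\to0$ as $y\to\infty$. Comparing the resulting bounds for $x$ and for $e$, we see that
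$$
M_k^{-2}e^{-\eps_k|x|}\le\liminf_{y\to\infty}K(x,y)\le\limsup_{y\to\infty}K(x,y)\le M_k^2e^{\eps_k|x|}.
$$
As $k$ was arbitrary, $K(x,y)\to1$ for every $x$.

\smallskip

The implication (ii)$\Rightarrow$(iii) is trivial.

\smallskip

(iii)$\Rightarrow$(i). Put $\chi(x)=\lim_yK(x,y)$. The identity $K(x_1x_2,y)=K(x_1,y)K(x_2,x_1^{-1}y)$ shows that $\chi$ is a homomorphism $G\to(0,\infty)$. If $\chi(x)>1$, then $x$ has infinite order and $g(x^{-n-1})/g(x^{-n})\to\chi(x)$, which is impossible as $g$ is bounded. Hence $\chi\equiv1$.

Fix $\eps>0$. Then $g(sy)\ge e^{-\eps}g(y)$ for all $s\in S$ and all but finitely many $y$. Multiplying such inequalities along a geodesic, as is done for exit measures in~\cite{AK}, we find $c>0$ such that $g(y)>ce^{-\eps|y|}$ for all $y$. If $G$ had exponential growth, then by Lemma~\ref{lem:level} the ball of radius $r$ would have at most $Cc^{-3}e^{3\eps r}$ elements. Since $\eps$ was arbitrary, this is a contradiction.
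\end{proof}

\begin{example}
Let $G$ be a finitely generated amenable group of exponential growth, such as a lamplighter group, and let $\mu$ be as in Corollary~\ref{cor:amen}. Every generating measure on such a group is transient~\cite{W}. By Theorem~\ref{thm:martin} the Martin boundary of $\mu$ has more than one point, although the only harmonic Martin kernel is the constant one. On the other hand, every group of intermediate growth, in particular the Grigorchuk group, carries a symmetric walk whose entire Martin boundary is a point.
\end{example}

\bigskip

\section{Fixed points in cones}\label{sec:cones}

Let $G$ be a countable amenable group and $\mu$ be as in Corollary~\ref{cor:amen}. Assume $G$ acts on a locally compact space and $\nu$ is a $\mu$-stationary Radon measure. For every compact set $A$ the function $x\mapsto(x\nu)(A)$ is positive and harmonic, so $\nu$ is invariant. For example, the group of transformations $t\mapsto2^nt+b$, $n\in\mathbb Z$, $b\in\mathbb Z[1/2]$, preserves no nonzero Radon measure on $\mathbb R$, so there is no nonzero $\mu$-stationary one either. In contrast, for finitely supported generating measures every cocompact action has a nonzero stationary Radon measure~\cite{AHPTZ}.

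The existence of invariant elements in general cones was studied by Jenkins~\cite{J} and Monod~\cite{Mo}. Consider an action of a group $G$ by continuous linear maps on a locally convex space $E$, preserving a proper weakly complete convex cone $C$. The action is \emph{locally bounded} if some nonzero element of $C$ has a bounded orbit. It is \emph{of cobounded type} if there is $f\in E'$ such that for every $\phi\in E'$ there are $x_1,\dots,x_m\in G$ with $\pm\phi\le\sum_ix_if$ on $C$. The group $G$ has the \emph{fixed-point property for cones} if every locally bounded action of cobounded type fixes a nonzero element of $C$.

\begin{theorem}\label{thm:cones}
A group has the fixed-point property for cones if and only if all its finitely generated subgroups have subexponential growth.
\end{theorem}

The ``if'' part is proved in~\cite{Mo}. It follows from the theorem that the property is preserved by finite direct products, and that it is a quasi-isometry invariant of finitely generated groups.

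The converse does not use the splitting of Section~\ref{sec:inv}, but it again comes down to replacing an unbounded positive solution by a bounded one and finding a strict contraction. The next lemma is closely related to R.~Lyons's use of geodesic spanning trees and their branching numbers in~\cite{L}.

\begin{lemma}\label{lem:weight}
Assume a finite symmetric set $S\subset G$ generates a subgroup of exponential growth. Then there are $\lambda>1$ and functions $f,f_s\colon G\to[0,1]$, $s\in S$, such that $f(e)=1$ and
\begin{equation}\label{eq:weight}
\sum_{s\in S}f_s(x)\le f(x),\qquad\sum_{s\in S}f_s(sx)=\lambda f(x)\quad\text{for all }x\in G.
\end{equation}
\end{lemma}

\begin{proof}
Since the functions can be extended by zero, we may assume that $S$ generates $G$. Let $\Sigma_n$ be the sphere of radius $n$, and choose $\lambda$ such that $1<\lambda<\lim_n|\Sigma_n|^{1/n}$. For every $y\ne e$ choose $\sigma(y)\in S$ such that $|\sigma(y)^{-1}y|=|y|-1$, and call $\sigma(y)^{-1}y$ the parent of $y$. This turns $G$ into a tree rooted at $e$.

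Let $d_n(x)$ be the number of descendants of $x$ in $\Sigma_n$, where $x$ counts as its own descendant, and put $F_n(x)=\lambda^{|x|}d_n(x)$. Let $F_{n,s}(y)$ be $F_n(y)$ if $y\ne e$ and $\sigma(y)=s$, and $0$ otherwise. Then $\sum_sF_{n,s}\le F_n$. Since $\sum_sF_{n,s}(sx)$ is the sum of $F_n$ over the children of $x$, we also have
$$
\sum_sF_{n,s}(sx)=\lambda F_n(x)\quad\text{for }|x|<n.
$$

Let $x_n$ be a point where the finitely supported function $F_n$ is maximal. Then $|x_n|\le n$ and
$$
|\Sigma_n|=F_n(e)\le F_n(x_n)\le\lambda^n|S|^{n-|x_n|}.
$$
By the choice of $\lambda$ it follows that $n-|x_n|\to\infty$. The functions
$$
x\mapsto\frac{F_n(xx_n)}{F_n(x_n)}\qquad\text{and}\qquad x\mapsto\frac{F_{n,s}(xx_n)}{F_n(x_n)}
$$
take values in $[0,1]$, so along a subsequence they converge pointwise to functions $f$ and $f_s$, with $f(e)=1$. For every fixed $x$ we have $|xx_n|<n$ for all large $n$, and therefore \eqref{eq:weight} holds.
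\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cones}]
Assume $G$ has a finitely generated subgroup of exponential growth, and take $\lambda$, $f$ and $f_s$ from Lemma~\ref{lem:weight}. Let $G$ act on functions by $(x\phi)(y)=\phi(x^{-1}y)$. As in~\cite{Mo}, consider the space $V$ of real functions $\phi$ on $G$ such that $|\phi|$ is dominated by a finite sum of translates of $f$. Let $E$ be the algebraic dual of $V$ with the topology of pointwise convergence on $V$, and let $C\subset E$ be the cone of positive functionals.

The space $E$ is weakly complete and $E'=V$. The cone $C$ is closed, and it is proper because $V$ is spanned by its positive elements. The action is of cobounded type by the definition of $V$. It is locally bounded, since evaluation at $e$ is a nonzero element of $C$ and all functions in $V$ are bounded.

Let $I\in C$ be a fixed point. We have $f_s\in V$ and $\lambda f=\sum_ss^{-1}f_s$, so
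$$
\lambda I(f)=\sum_sI(f_s)\le I(f).
$$
Hence $I(f)=0$. By invariance and positivity it follows that $I=0$.
\end{proof}

\begin{remark}
Groups with the fixed-point property for cones are supramenable~\cite{Mo}. Our function $f$ is not the characteristic function of a set, and Theorem~\ref{thm:cones} does not decide Rosenblatt's question~\cite{R1} whether a supramenable group can have exponential growth. It shows that this question is equivalent to asking whether supramenability is strictly weaker than the fixed-point property for cones.
\end{remark}

\bigskip

\section{Locally compact and quantum analogues}\label{sec:quantum}

Apart from \eqref{eq:reiter}, the proofs of Lemma~\ref{lem:split} and Proposition~\ref{prop:main} use only the following facts. Signed measures form a unital Banach algebra in which products of positive elements are positive. The norm is additive and multiplicative on positive elements. Every element satisfies $\pm\nu\le|\nu|$ for a positive element $|\nu|$ of the same norm. The map $\nu\mapsto\check\nu$ is an isometric involutive anti-automorphism preserving positivity. Finally, $\nu\mapsto\nu(h)$ is countably additive on positive elements. We give two further settings where these facts are available.

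\begin{theorem}\label{thm:lc}
Every amenable second countable locally compact group $G$ admits a symmetric absolutely continuous probability measure $\mu$ of full support such that every Borel function $h\colon G\to[0,\infty)$ with $P_\mu h=h$ is constant.
\end{theorem}

For bounded $h$ this is the original form of Furstenberg's conjecture~\cite{KV,R2}.

\begin{proof}
By Reiter's condition there are absolutely continuous probability measures $u_m$ such that $\|\delta_xu_m-u_m\|\to0$ uniformly for $x$ in compact sets. Then $\|\nu u_m\|\to0$ for every signed measure $\nu$ with $\nu(G)=0$, so \eqref{eq:reiter} holds for arbitrary probability measures $\omega_i$.

Take a countable base of relatively compact open sets which is closed under finite intersections, and let the $\omega_i$ be the normalized restrictions of a left Haar measure to its nonempty members. Run the construction of Proposition~\ref{prop:main} with a symmetric absolutely continuous measure $\alpha$ of full support. The absolutely continuous measures form an ideal, so all the $\alpha_k$, and hence $\mu$, are absolutely continuous. We get $\omega_i(h)=h(e)$ for all $i$. Therefore $h=h(e)$ almost everywhere, and then $h=P_\mu h$ is constant.
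\end{proof}

Next, let $H$ be a discrete quantum group, so that $\ell^\infty(H)$ is the $\ell^\infty$-direct sum of full matrix algebras $B(H_s)$, $s\in I$. We assume that $I$ is countable. The predual $\ell^1(H)$ is a Banach algebra with the product $\omega\phi=(\omega\otimes\phi)\Delta$, and its unit is the counit $\eps$. We write $\check\phi$ for the composition of $\phi$ with the unitary antipode.

For a positive $\omega\in\ell^1(H)$ and a positive element $x=(x_s)_s$ of $\prod_sB(H_s)$, put $\omega(x)=\sum_s\omega(x_s)\in[0,\infty]$. We call $x$ \emph{harmonic} with respect to a normal state $\phi$ if $(\omega\phi)(x)=\omega(x)$ for all positive $\omega\in\ell^1(H)$. This means that $(\iota\otimes\phi)\Delta(x)=x$. The convention of~\cite{MN} is the opposite one, and the two are interchanged by the unitary antipode.

\begin{theorem}\label{thm:quantum}
The discrete quantum group $H$ is amenable if and only if there is a faithful normal state $\phi=\check\phi$ on $\ell^\infty(H)$ such that every positive $\phi$-harmonic element of $\prod_sB(H_s)$ is a scalar.
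\end{theorem}

The corresponding statement for bounded elements is due to Kalantar, Neufang and Ruan~\cite{KNR}. If $H$ is not of Kac type, then by a result of Izumi~\cite{I} the state $\phi$ cannot be chosen invariant under the adjoint action of the dual compact quantum group.

\begin{proof}
If all bounded harmonic elements are scalars, then $H$ is amenable by~\cite{KNR}. Conversely, assume $\ell^\infty(H)$ has an invariant mean. By Day's convexity argument there is a net of normal states $u_m$ such that $\|\omega u_m-\omega(1)u_m\|\to0$ for all $\omega\in\ell^1(H)$. So \eqref{eq:reiter} holds for arbitrary normal states $\omega_i$, with $\eps$ in place of $\delta_e$.

The hermitian part of $\ell^1(H)$ has the properties listed at the beginning of this section, with $|\omega|=\omega_++\omega_-$ given by the Jordan decomposition. Let us check Lemma~\ref{lem:split} for $\phi=L+U$ and a positive harmonic element $x$. If $\omega\ge0$ is supported on one block, then $\omega(x)<\infty$ and
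$$
(\omega L^n)(x)\le(1+c)^{-n}(\omega\phi^n)(x)=(1+c)^{-n}\omega(x)\to0.
$$
Hence $\omega(x)=(\omega RU)(x)$ as before. The same identity for an arbitrary $\omega\ge0$ follows by summing over the blocks.

Now choose states $\omega_i$, each supported on one block, whose linear span contains $B(H_s)^*$ for every $s$. Run the construction of Proposition~\ref{prop:main} with a faithful normal state $\alpha=\check\alpha$. It produces a state $\phi=\check\phi\ge\alpha/2$ such that $\omega_i(x)=\eps(x)$ for all $i$ and all positive harmonic elements $x$. It follows that $x=\eps(x)1$.
\end{proof}

\bigskip

\end{document}
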